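# Continuous families of minimal discs with one Jordan curve at infinity, and minimal fibres with curvature close to one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the folklore conjecture that no Jordan curve in $\partial_\infty\mathbb H^3$ bounds a one-parameter family of minimal surfaces. A double logarithmic spiral bounds either exactly one minimal surface, or a family of area-minimizing discs that foliates an open set, and we determine the threshold. We also answer a question of Huang and Lowe: in every genus, minimal fibres of closed hyperbolic 3-manifolds can have maximal principal curvature arbitrarily close to 1. The second construction is built on one of the one-variable solutions of the cosh-Gordon equation used by Nguyen, Schlenker and Seppi.

## 1. Introduction

### 1.1 The asymptotic Plateau problem

A Jordan curve $\Lambda\subset\partial_\infty\mathbb H^3$ *bounds* a surface $\Sigma\subset\mathbb H^3$ if $\Sigma$ is properly embedded and $\partial_\infty\Sigma=\Lambda$. Huang, Lowe and Seppi [HLS, §1.3] list the following folklore conjecture among the major open questions of the field.

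**Conjecture.** No Jordan curve in $\partial_\infty\mathbb H^3$ bounds a one-parameter family of minimal surfaces.

The previously known non-uniqueness results are all compatible with it:

- Anderson [An] found a curve bounding infinitely many minimal surfaces of positive genus.
- Huang and Wang [HW] found curves bounding arbitrarily large finite numbers of minimal discs.
- Huang, Lowe and Seppi [HLS] found a quasicircle bounding uncountably many stable minimal discs, indexed by $2^{\mathbb N}$. This was the strongest result.

For $a>0$ let
$$\Lambda_a=\{\pm e^{(1+ia)t}:t\in\mathbb R\}\cup\{0,\infty\}.$$
This is the image of $\mathbb R\cup\{\infty\}$ under the bi-Lipschitz map $\zeta\mapsto\zeta|\zeta|^{ia}$, so it is a quasicircle. It is analytic except at $0$ and $\infty$, and it bounds a minimal helicoid $H_a$.

Wang [Wa] showed that $H_a$ is stable exactly when $a\le a_c\approx2.18$. Pastras [Pa] found stable screw-invariant competitors for $a>a_c$; see [GKRB] for further results on invariant solutions. Our surfaces are not invariant.

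**Theorem A.** *Let $a_c$ be the unique positive zero of*
$$a\longmapsto\int_0^\infty\frac{\sqrt{\cosh^2\rho+a^2\sinh^2\rho}-\cosh2\rho}{\sinh^2\rho\,\cosh^2\rho}\,d\rho .$$

1. *If $a>a_c$, then $\Lambda_a$ bounds a smooth family $(\Sigma_s)_{s\in\mathbb R}$ of pairwise disjoint area-minimizing discs that foliates an open subset of $\mathbb H^3$.*
2. *If $a>a_c$, then $\Lambda_a$ also bounds a smooth one-parameter family of pairwise non-congruent minimal discs.*
3. *If $a\le a_c$, then $H_a$ is the only minimal surface bounded by $\Lambda_a$.*

So the conjecture fails even if "family" is taken to mean a foliation by area-minimizing discs. It also fails if surfaces are counted up to isometry. The related conjectures of Anderson and of Hass–Thurston on *closed* minimal surfaces are not addressed here.

### 1.2 The curvature gap for fibres

Let $\lambda(\Sigma)$ be the maximum absolute value of the principal curvatures of $\Sigma$. By Uhlenbeck [Uh], a minimal fibre of a closed fibred hyperbolic 3-manifold has $\lambda\ge1$.

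Breslin [Br] proved that $\lambda>1+\varepsilon(g,r)$ if the fibre has genus $g$ and the manifold has injectivity radius at least $r$. Huang and Lowe [HL, Theorem C] proved this for doubly degenerate manifolds, and asked to what extent it holds without the hypothesis on the injectivity radius. Farre and Vargas Pallete [FVP] obtained gaps for least-area fibres along certain sequences whose injectivity radius tends to zero.

**Theorem B.** *For every $g\ge2$ and $\varepsilon>0$ there is a closed hyperbolic 3-manifold, fibring over the circle with fibre of genus $g$, that contains an embedded, strictly stable minimal surface $\Sigma$ isotopic to the fibre with $\lambda(\Sigma)<1+\varepsilon$.*

Thus Uhlenbeck's bound is sharp in every genus. Passing to infinite cyclic covers shows that the hypothesis on the injectivity radius cannot be removed from [HL, Theorem C]. That theorem is sometimes quoted without the hypothesis, as in [Ve, §5.2], but the current version of [HL] includes it. We do not claim that our fibres have least area.

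### 1.3 The idea

Nguyen, Schlenker and Seppi [NSS] deform a closed minimal surface with $\lambda=1$ to a surface with $\lambda<1$, by prescribing the Hessian of a normal variation along the locus of maximal curvature. Their key step identifies the only obstruction, a geodesic arc in this locus. Such an arc forces the surface to be a *model*: a solution of $\Delta u=2\cosh 2u$ depending on one variable, and hence invariant under a one-parameter group [NSS, §3.2].

They use the models to reach a contradiction. We use one of them as a building block for Theorem B.

- In Theorem A, the helicoid $H_a$ can also be viewed as a model, with minimum value $u=-\frac12\log a$, attained along an asymptotic line. Once it is unstable, a minimizer containing one of its rulings cannot be a model. The symmetry group then moves that minimizer while preserving its boundary.
- For Theorem B we use the parabolic model, the "mouse-hole". By [NSS], no closed minimal surface with $\lambda\le1$ contains an exact piece of it. We glue it in approximately.

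Obtaining a continuum of minimizers from a symmetry of the boundary goes back to Morgan [Mo]. The leaves in Theorem A(1) are analogous to Bangert's heteroclinic minimizers [Ba] and to Jenkins–Serrin graphs. Joining cusp ends by annuli is the Freedman tubing construction, and the cusped manifolds in §6 are Agol's [Ag].

## 2. The screw-invariant models

Parametrize the upper half-space $\mathbb C\times\mathbb R_{>0}$ by
$$(\rho,\psi,t)\longmapsto e^t\big(\tanh\rho\;e^{i(\psi+at)},\ \operatorname{sech}\rho\big).$$
Here $\rho$ is the distance to the vertical axis, and the metric is
$$d\rho^2+\sinh^2\rho\,(d\psi+a\,dt)^2+\cosh^2\rho\,dt^2 .$$

Let $B\subset\mathbb C$ be the open unit disc, $\delta=(-1,1)$ its real diameter, and $B^\pm$ its open upper and lower halves. Put $\Pi=\tanh\rho\,e^{i\psi}$. Then $(\Pi,t)$ identifies $\mathbb H^3$ with $B\times\mathbb R$, and $\overline{\mathbb H^3}\setminus\{0,\infty\}$ with $\overline B\times\mathbb R$. In these terms
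$$H_a=\delta\times\mathbb R,\qquad \Lambda_a\setminus\{0,\infty\}=\{\pm1\}\times\mathbb R .$$

The level sets of $t$ are totally geodesic planes. The maps
$$T_s(p,t)=(p,t+s),\qquad \sigma(p,t)=(\bar p,-t),\qquad\sigma'(p,t)=(-\bar p,-t)$$
are isometries preserving $\Lambda_a$. Let $X=\partial_t$ be the Killing field of $T_s$, and set
$$V=|X|=\sqrt{\cosh^2\rho+a^2\sinh^2\rho},\qquad f=\sinh\rho\cosh\rho,\qquad w=f'=\cosh2\rho .$$

The convex hull $\mathcal C$ of $\Lambda_a$ is $T$-invariant and has ideal boundary $\Lambda_a$. Therefore
$$\overline{\Pi(\mathcal C)}\cap\partial B=\{\pm1\}.\tag{1}$$

For a curve $\gamma\subset B$, the area of $\gamma\times[0,1]$ is the length of $\gamma$ in the complete metric $V^2d\rho^2+f^2d\psi^2$. So $\gamma\times\mathbb R$ is minimal exactly when $\gamma$ is a geodesic of this metric.

By Clairaut's relation, the complete geodesics are the diameters and the rotations of curves $\gamma_c$, $c>0$. The curve $\gamma_c$ is given on $\{f\ge c\}$ by
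$$\Big|\psi-\frac\pi2\Big|=\Theta_c(\rho):=\int_c^{f(\rho)}\frac Vw\,\frac{c\,df}{f\sqrt{f^2-c^2}}.\tag{2}$$
Write $\Theta(c)=\Theta_c(\infty)$. The measure $c\,df/(f\sqrt{f^2-c^2})$ on $(c,\infty)$ has mass $\pi/2$. The factor $V/w$ equals $1$ at $\rho=0$ and tends to $0$ at infinity. Hence
$$\lim_{c\to\infty}\Theta(c)=0,\qquad \lim_{c\to0}\Theta_c(\rho)=\pi/2\quad\text{for each }\rho>0.\tag{3}$$

Substituting $f^2=c^2+x^2$ gives
$$\Theta(c)-\frac\pi2=c\,J(c),\qquad J(c)=\int_0^\infty k(c^2+x^2)\,dx,\qquad k(f^2)=\frac{V-w}{wf^2}.$$
Put $b=(a^2-1)/2$. Since $V^2-w^2=(w-1)(b-w)$ and $4f^2=w^2-1$, we have
$$k=\frac{4(b-w)}{P(w)},\qquad P(w)=w(w+1)(V+w).\tag{4}$$
So $J$ is continuous on $[0,\infty)$ and negative for large $c$.

The value $J(0)=\int_0^\infty(V-w)f^{-2}d\rho$ is the integral in Theorem A. It is continuous and strictly increasing in $a$. It is negative for $a\le\sqrt3$ by (4), and tends to $+\infty$ with $a$. Thus $a_c$ is well defined, and $J(0)>0$ exactly when $a>a_c$.

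**Lemma 1.** *If $a\le a_c$, then $\Theta(c)<\pi/2$ for all $c>0$. If $a>a_c$, there is exactly one $c_*>0$ with $\Theta(c_*)=\pi/2$.*

*Proof.* If $b\le1$, then $J<0$ by (4). Suppose $b>1$. As a function of $w$, $V$ is increasing and concave. Hence
$$G(w)=\frac2w\frac{P'(w)}{P(w)}=\frac2w\Big(\frac1w+\frac1{w+1}+\frac{V_w+1}{V+w}\Big)$$
is decreasing. Put $m=G(b)$ and $y=f^2$, so that $dw/dy=2/w$. Then
$$\frac{dk}{dy}+mk=\frac4{P(w)}\Big(-\frac2w+(b-w)\big(G(b)-G(w)\big)\Big)<0 .$$
So $e^{my}k(y)$ is strictly decreasing in $y$. It follows that
$$e^{mc^2}J(c)=\int_0^\infty e^{-mx^2}\,e^{m(c^2+x^2)}k(c^2+x^2)\,dx$$
is strictly decreasing in $c$. Both assertions follow. ∎

On $H_a$ use the coordinates $(\rho,t)\in\mathbb R^2$, with $\rho$ now signed. The induced metric is $d\rho^2+V^2dt^2$, of curvature $-V''/V=-1-a^2V^{-4}$. So the principal curvatures are $\pm aV^{-2}$, and the Jacobi operator is
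$$L+V^{-2}\partial_t^2,\qquad\text{where}\quad Ly=V^{-1}(Vy')'+(2a^2V^{-4}-2)y .$$
Set
$$\mathcal Q(y)=\int_{\mathbb R}\big(y'^2+(2-2a^2V^{-4})y^2\big)V\,d\rho .$$

The normal component $f/V$ of the Killing field $\partial_\psi$ is an unbounded solution of $Ly=0$. Reduction of order gives a second solution on $\rho>0$:
$$j(\rho)=\frac fV\int_\rho^\infty\frac V{f^2}=\frac1V\Big(1+f\int_\rho^\infty\frac{V-w}{f^2}\Big)>0 .$$
It satisfies
$$j(0)=1,\qquad j'(0^+)=J(0),\qquad j,\,j'=O(e^{-2\rho}).\tag{5}$$

**Lemma 2** (cf. [Wa]). *$H_a$ is stable if and only if $a\le a_c$. For $a>a_c$, the form $\mathcal Q$ takes negative values.*

*Proof.* If $J(0)\le0$, then $j(|\rho|)$ is a positive weak supersolution of the Jacobi equation, so $H_a$ is stable.

If $J(0)>0$, integration by parts gives $\mathcal Q(j(|\cdot|))=-2J(0)<0$. By approximation, $\mathcal Q(y)<0$ for some $y\in C_c^\infty(\mathbb R)$. Fix a nonzero $\chi\in C_c^\infty(\mathbb R)$. The second variation of area in the direction $y(\rho)\chi(t/R)$ is $R\,\mathcal Q(y)\int\chi^2+O(1/R)$, which is negative for large $R$. ∎

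## 3. The foliation: proof of Theorem A(1)

Let $a>a_c$. Write $\gamma_+=\gamma_{c_*}\subset B^+$, and let $\gamma_-\subset B^-$ be its complex conjugate. Both curves join $-1$ to $1$. They cut $B$ into three open discs: $A^+\subset B^+$, $A^-\subset B^-$, and a lens $D\supset\delta$.

The angle $\psi$ is strictly monotone along every non-radial geodesic. So Lemma 1 gives:

> $(*)$ The only complete geodesics in $B^+\cup\delta$ whose ideal endpoints lie in $\{\pm1\}$ are $\delta$ and $\gamma_+$.

We construct a minimal graph $t=u(p)$ over $D$, using two standard facts from geometric measure theory [Si, Chapter 7].

- **Existence.** A smooth Jordan curve in $\mathbb H^3$ bounds a mass-minimizing integral current. Its support is compact, lies in the convex hull of the curve, and is a smooth embedded minimal surface away from the curve.
- **Compactness.** Let sets $E_n$ minimize perimeter in open sets exhausting $\mathbb H^3$. Then a subsequence converges in $L^1_{\rm loc}$ to a perimeter-minimizing set $E$, and $\partial E_n\to\partial E$ locally in the Hausdorff sense. The boundary $\partial E$ is a smooth properly embedded surface, possibly empty. Its components are area-minimizing, and hence stable.

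We always represent such a set $E$ by the open set bounded by this surface.

**Step 1: compact graphs.** Let $\Gamma_n=\{\rho=n,\ t=n\sin\psi\}$. Let $S$ and $S'$ be the supports of two minimizers with boundary $\Gamma_n$, possibly equal. The tube $\{\rho\le n\}$ is strictly convex, so $S\setminus\Gamma_n$ and $S'\setminus\Gamma_n$ lie in its interior.

We claim that $T_sS\cap S'=\emptyset$ for all $s>0$. This is the classical sliding argument. If the claim fails, take the largest $s>0$ for which the intersection is nonempty. Since $T_s\Gamma_n\cap\Gamma_n=\emptyset$, the intersection is a compact subset of the open tube.

Two minimal surfaces that meet at a point without coinciding near it have transverse intersection points nearby. Such points would persist when $s$ increases. So $T_sS$ and $S'$ coincide near every common point, and their intersection is a closed minimal surface in $\mathbb H^3$. This is impossible, and the claim follows.

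Every orbit $\{p\}\times\mathbb R$ in the open tube links $\Gamma_n$, so it meets both $S$ and $S'$. By the claim, $S=S'$ and this set is the graph of a function $u_n$. The function is continuous because its graph is compact.

Since $\sigma\Gamma_n=\Gamma_n$, uniqueness gives $u_n(\bar p)=-u_n(p)$. In particular $u_n=0$ on $\delta$. The maximum principle, applied with the planes $\{t=\text{const}\}$, then gives $u_n\ge0$ on the upper half of its domain. By the constancy theorem the minimizing current is a multiple of the graph. Hence $E_n=\{t<u_n\}$ minimizes perimeter in the open tube.

**Step 2: the limit.** Let $E$ be a subsequential limit of the $E_n$. It has the following properties.

- (a) $T_{-s}E\subset E$ for $s>0$.
- (b) $\delta\times\{0\}\subset\partial E$, and $\sigma E=\mathbb H^3\setminus\overline E$.
- (c) $E$ contains $B^+\times(-\infty,0)$ and is disjoint from $B^-\times(0,\infty)$.
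- (d) $\partial E\subset\mathcal C$.

The first three pass to the limit from Step 1. For (d), consider a sequence of points $x_n\in\Gamma_n$. Along a subsequence, either $|t|\to\infty$, or $t$ is bounded and $\sin\psi\to0$. So the curves $\Gamma_n$ accumulate only on $\Lambda_a$. A half-space whose closure in $\overline{\mathbb H^3}$ misses $\Lambda_a$ therefore misses $\Gamma_n$, and hence the graph of $u_n$, for large $n$. This proves (d).

Let $\nu$ be the outward normal of $E$. By (a), the Jacobi field $\langle X,\nu\rangle$ is nonnegative. By the strong maximum principle, each component of $\partial E$ is either $T$-invariant or everywhere transverse to $X$.

Let $\Sigma$ be the component containing $\delta\times\{0\}$. If it were invariant, it would equal $H_a$, which is unstable by Lemma 2. So **$\Sigma$ is transverse to $X$.**

**Step 3: $\Sigma$ is a graph over $D$.** As $s\to+\infty$, the sets $T_{-s}E$ decrease to a $T$-invariant perimeter minimizer $A\times\mathbb R$. Its boundary lies in $\mathcal C$, and $A\subset B^+$ by (c). By (1), (c) and (d), $A$ contains all points of $B$ sufficiently close to $i$.

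So $\partial A$ is a nonempty union of geodesics of the kind described in $(*)$. It cannot contain $\delta$, because $H_a$ is unstable. Therefore $A=A^+$.

It follows that $A^+\times\mathbb R\subset E$, and by (b) that $A^-\times\mathbb R$ misses $\overline E$. Hence $\partial E\subset\overline D\times\mathbb R$.

For $p\in D$, the convergence $T_{-s}E\to A^+\times\mathbb R$ shows that $(p,s)\notin\overline E$ for large $s$. Applying this to $\bar p$ and using (b), we get $(p,-s)\in E$ for large $s$. So every orbit over $D$ meets $\partial E$.

Suppose $\gamma\times\mathbb R$ is an invariant component of $\partial E$. It is disjoint from $\Sigma$, so $\gamma\cap\delta=\emptyset$. By (d), $(*)$ and symmetry, $\gamma=\gamma_\pm$. Thus $\partial E$ is transverse to $X$ everywhere over $D$.

By (a), an orbit has at most one transverse intersection with $\partial E$. So $\partial E\cap(D\times\mathbb R)$ is the graph of a smooth function $u:D\to\mathbb R$. This graph is connected and contains $\delta\times\{0\}$, so it lies in $\Sigma$. Conversely, $\Pi(\Sigma)$ is open by transversality and lies in $\overline D$, so it lies in $D$. Hence $\Sigma$ is exactly the graph of $u$. In particular, it is a properly embedded area-minimizing disc.

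**Step 4: the ideal boundary.** By (d), $\partial_\infty\Sigma\subset\Lambda_a$. Since $\Sigma$ is closed in $\mathbb H^3$, $|u|\to\infty$ at every point of $\gamma_\pm$. By (c), the limit is $+\infty$ on $\gamma_+$ and $-\infty$ on $\gamma_-$.

For large $r$, the circle $\{\rho=r\}$ meets $D$ in two arcs running from $\gamma_-$ to $\gamma_+$. On each arc, $u$ takes every real value. The arcs shrink to $\pm1$ as $r\to\infty$. Hence $\{\pm1\}\times\mathbb R\subset\partial_\infty\Sigma$, and so $\partial_\infty\Sigma=\Lambda_a$.

The discs $\Sigma_s=T_s\Sigma=\{t=u+s\}$ are all bounded by $\Lambda_a$, and they foliate $D\times\mathbb R$. ∎

## 4. Non-congruent discs: proof of Theorem A(2)

Let $a>a_c$. We find normal graphs over $H_a$ that are periodic in $t$, treating the period as a bifurcation parameter.

**A tubular neighbourhood.** The second fundamental form of $H_a$ is bounded together with all its derivatives. Moreover, points of $H_a$ at ambient distance $d\le1$ have intrinsic distance at most $Cd$. For bounded $\rho$, this follows from $T$-invariance and compactness. For large $\rho$, we have $|\nabla\psi|=V/f\to0$, so the two points lie on the same half of $H_a$. The bound then follows from $|\nabla\rho|=1$ and $|\nabla t|=1/\cosh\rho$.

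Thus $H_a$ has an embedded tubular neighbourhood of uniform width. The normal graph of a function $v$ with small $\|v\|_\infty$ is therefore a properly embedded disc bounded by $\Lambda_a$. The supremum of the distance to $H_a$ on this disc is $\|v\|_\infty$.

**The equation.** Put $\tau=\kappa t$ with $\kappa>0$. Give $\mathbb R\times(\mathbb R/2\pi\mathbb Z)$ the metric $d\rho^2+V^2d\tau^2$, which has bounded geometry. Let $\mathcal X\subset C^{2,\alpha}$ and $\mathcal Y\subset C^{0,\alpha}$ be the spaces of functions with finite uniform Hölder norm that satisfy $v(-\rho,-\tau)=v(\rho,\tau)$.

The isometry $\sigma'$ preserves each side of $H_a$ and acts on it by $(\rho,t)\mapsto(-\rho,-t)$. So the mean curvature of the normal graph of $v(\rho,\kappa t)$, taken as a trace, defines a smooth map $F(\kappa,v)\in\mathcal Y$ for small $v\in\mathcal X$. It satisfies
$$F(\kappa,0)=0,\qquad D_vF(\kappa,0)=\mathcal L_\kappa:=L+\kappa^2V^{-2}\partial_\tau^2 .$$

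The operator $\mathcal L_\kappa-2a^2V^{-4}$ has the form $\Delta-2$. It is an isomorphism $\mathcal X\to\mathcal Y$ by the maximum principle, exhaustion and Schauder estimates. Multiplication by the decaying function $2a^2V^{-4}$ is compact from $\mathcal X$ to $\mathcal Y$. So $\mathcal L_\kappa$ is Fredholm of index zero.

**The kernel.** Define $\kappa_0>0$ by
$$-\kappa_0^2=\inf\Big\{\mathcal Q(y):\ y\in H^1(V\,d\rho),\ \int y^2V^{-1}d\rho=1\Big\}.$$
The infimum is at least $-2a^2$, and it is negative by Lemma 2. It is attained because $H^1(Vd\rho)$ embeds compactly in $L^2(V^{-1}d\rho)$. The ground state $y_0$ is positive, simple and even, and $Ly_0=\kappa_0^2V^{-2}y_0$.

The $n$-th Fourier coefficients of an element of $\ker\mathcal L_{\kappa_0}$ are bounded solutions of $Ly=n^2\kappa_0^2V^{-2}y$. As $\rho\to+\infty$, this equation converges exponentially to $y''+y'-2y=0$, whose exponents are $1$ and $-2$. The end $\rho\to-\infty$ is symmetric. So bounded solutions, and also $y_0$, decay like $e^{-2|\rho|}$ together with their derivatives. There are three cases.

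- For $n\ge2$, the solution vanishes by the definition of $\kappa_0$.
- For $n=0$, it is a multiple of $j(|\rho|)$ on each half-line. It vanishes by (5), since it is $C^1$ and $J(0)\ne0$.
- For $n=1$, it is a multiple of $y_0$.

The symmetry excludes $y_0\sin\tau$, so the kernel is spanned by $v_*=y_0\cos\tau$.

**Bifurcation.** By integration by parts, the range of $\mathcal L_{\kappa_0}$ is annihilated by $h\mapsto\iint hv_*V\,d\rho\,d\tau$. On the other hand,
$$\iint\big(\partial_\kappa\mathcal L_{\kappa}|_{\kappa_0}v_*\big)\,v_*V\,d\rho\,d\tau=-2\pi\kappa_0\int y_0^2V^{-1}d\rho\ne0 .$$
So the kernel is one-dimensional, the range has codimension one, and the transversality condition holds. These are the hypotheses of the Crandall–Rabinowitz theorem [CR]. It gives a smooth curve of solutions $F(\kappa(s),v_s)=0$ with
$$\kappa(0)=\kappa_0,\qquad v_s=s(v_*+z_s),\qquad z_0=0.$$
For small $s$, their graphs are minimal discs bounded by $\Lambda_a$.

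An isometry between two of these discs preserves $\Lambda_a$, and hence its pair of non-smooth points $\{0,\infty\}$. It therefore preserves $H_a$, which is the union of the geodesics perpendicular to the axis with endpoints on $\Lambda_a$. So the two discs have the same value of $\|v_s\|_\infty$.

For $s\ge0$ we have $\|v_s\|_\infty=sN(s)$, where $N$ is Lipschitz and $N(0)>0$. This is strictly increasing on some interval $[0,s_0)$. The discs with $s\in[0,s_0)$ are therefore pairwise non-congruent. ∎

## 5. Uniqueness: proof of Theorem A(3)

Let $a\le a_c$. By [HLS, Theorem 1.1], a Jordan curve bounds a unique minimal surface if and only if it bounds a unique stable minimal disc. By Lemma 2, $H_a$ is such a disc. Let $S$ be any such disc, and let $K$ be the closure of $\Pi(S)$ in $\overline B$. Since $S\subset\mathcal C$, (1) gives $K\cap\partial B\subset\{\pm1\}$.

Let $U_c$ be the closure in $\overline B$ of $\{f\ge c,\ |\psi-\pi/2|\le\Theta_c(\rho)\}$. These sets vary continuously with $c$, and they avoid $\pm1$ by Lemma 1. By (3), they shrink to $\{i\}$ as $c\to\infty$, and each point of $B^+$ lies in $U_c$ for small $c$.

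Suppose $K$ meets $B^+$. Then there is a largest $c$ with $K\cap U_c\neq\emptyset$. For this $c$, the intersection is a compact subset of $\gamma_c$.

Let $p$ be a point of the intersection, and choose $(p_n,t_n)\in S$ with $p_n\to p$. Complete stable minimal surfaces in $\mathbb H^3$ have uniformly bounded curvature [Sc]. So discs of a fixed size in $T_{-t_n}S$, centred at $(p_n,0)$, subconverge to a minimal disc through $(p,0)$.

This disc is contained in $K\times\mathbb R$, so it lies on one side of $\gamma_c\times\mathbb R$. By the maximum principle it is contained in $\gamma_c\times\mathbb R$. Thus $K\cap\gamma_c$ is open in $\gamma_c$. It is also compact and nonempty, which is impossible.

So $K$ misses $B^+$, and likewise $B^-$. Hence $S\subset H_a$, and therefore $S=H_a$. ∎

## 6. Proof of Theorem B

Fix a closed oriented surface $S$ of genus $g$. All constants below are independent of the large integer $n$.

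**Step 1: manifolds with wide cusps.** We use Agol's construction [Ag, Lemma 2.3 and its proof]. Let $W$ be a one-holed torus or a four-holed sphere, and let $\alpha,\alpha'\subset W$ be curves related by an elementary move of pants decompositions. Remove $\partial W\times[0,1]$, $\alpha\times\{0\}$ and $\alpha'\times\{1\}$ from $W\times[0,1]$. The resulting *block* has a hyperbolic metric made of one or two regular ideal octahedra. Its cusps have rank one, and its boundary consists of totally geodesic thrice-punctured spheres.

Now take a loop of elementary moves, parametrized by $S^1$, in which no curve persists throughout. For each maximal time interval during which a curve belongs to the decomposition, remove one level copy of that curve from $S\times S^1$. The link complement is a complete finite-volume hyperbolic manifold. It is obtained by gluing one block per move along the thrice-punctured spheres.

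Fix a pants decomposition $\{\alpha_1,\dots,\alpha_{3g-3}\}$ at time $0$. Choose an elementary move $\alpha_i\to\alpha_i'$ for each $i$, supported in a subsurface $W_i$. Our loop has $3g-3$ rounds, and round $i$ repeats $\alpha_i\to\alpha_i'\to\alpha_i$ exactly $n$ times.

Let $N_n$ be the resulting manifold, where the link components present at time $0$ are placed at $\alpha_i\times\{0\}$. The rest of $S\times\{0\}$ is realized by a union $Y$ of disjoint totally geodesic thrice-punctured spheres.

Describe each cusp in upper half-space coordinates $(x,y,z)$ in which the level longitude acts by $y\mapsto y+1$. By Shimizu's lemma, the horoballs $\{z>1\}$ project to disjoint embedded cusp neighbourhoods. Each cusp is a cyclic union of slabs $\{x_0\le x\le x_1\}$, one for each adjacent cusp of a block. There are only two types of block, so the widths of these slabs lie in a fixed interval $[d_0,d_1]\subset(0,\infty)$.

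Two ends of $Y$ enter the cusp of $\alpha_i\times\{0\}$. They cut it into two slabs, each of width between $d_0$ and $Cn$. A pair of pants adjacent to $\alpha_i$ has a boundary curve $\alpha_j$ with $j\ne i$, so $\alpha_i\subset\partial W_j$. All $2n$ blocks of round $j$ then contribute to the same one of the two slabs. Write that slab as
$$\{|x|\le d/2\},\qquad 2nd_0\le d\le Cn,$$
where $d$ depends on $i$.

**Step 2: inserting the parabolic model.** Put $\Phi(r)=\int_0^r s^2(1-s^4)^{-1/2}ds$, and define $R$ by $R\,\Phi(1)=d/2$. Then $R$ is comparable to $n$. The mouse-hole ([dCD]; see also [GKRB, §3.1]) is the smooth complete minimal surface
$$|x|=d/2-R\,\Phi(z/R),\qquad 0<z\le R .$$

Let $s$ be the signed distance along it from the horocycle $\{z=R\}$. Its metric is $ds^2+R^{-2}\cosh(2s)\,dy^2$. Its principal curvatures are $\pm\mu$, where
$$\mu=(z/R)^2=\operatorname{sech}2s\le1.$$
From $\Delta=\partial_s^2+\tanh(2s)\,\partial_s$ we get $\Delta\mu=2\mu-6\mu^3$. Its Jacobi operator $\Delta+2\mu^2-2$ therefore satisfies
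$$-(\Delta+2\mu^2-2)(1+\mu)=2-2\mu^2+4\mu^3\ge\tfrac{52}{27}.\tag{6}$$
As in [NSS], the zeroth-order term vanishes on the locus $\{\mu=1\}$, and the Hessian of the test function supplies the sign there.

Fix a smooth cutoff $\eta(z)\in[0,1]$, equal to $0$ for $z\le2$ and to $1$ for $z\ge3$. In the cusp of each $\alpha_i\times\{0\}$, replace the two ends of $Y$ by the annulus
$$|x|=d/2-\eta(z)\,R\,\Phi(z/R),\qquad 1\le z\le R .$$
This gives a closed embedded surface $S_n\subset N_n$. After each link component $\alpha_i\times\{0\}$ is pushed slightly up or down, $S_n$ is isotopic to $S\times\{0\}$ in the link complement.

On $\{2\le z\le3\}$, both $R\,\Phi(z/R)$ and $\mu=(z/R)^2$ are $O(n^{-2})$ with all derivatives. So the following hold for large $n$.

- We have $\lambda(S_n)\le1$, and all derivatives of the second fundamental form $\mathrm{II}$ are bounded uniformly in $n$.
- The mean curvature $h_n$ of $S_n$ is $O(n^{-2})$ in $C^{0,\alpha}$.
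- Let $\varphi=1+\eta\mu$, extended by $1$, and let $\mathcal L=\Delta+|\mathrm{II}|^2-2$. By (6), $1\le\varphi\le2$ and $\mathcal L\varphi\le-1$.

**Step 3: correction to a minimal surface.** Suppose $v/\varphi$ has a positive maximum $m$. At a maximum point, $\mathcal Lv\le m\mathcal L\varphi\le-m$. Applying this to $\pm v$ gives
$$\|v\|_\infty\le2\|\mathcal Lv\|_\infty .$$
In particular, $\mathcal L$ is invertible.

The lifts of $S_n$ to $\mathbb H^3$ are graphs over discs of a uniform size, with uniform bounds. We take all Hölder norms on these lifts, so the short curves of $S_n$ play no role. Schauder estimates then give $\|v\|_{2,\alpha}\le C\|\mathcal Lv\|_{0,\alpha}$.

The normal graph of a small function $v$ has mean curvature $h_n+\mathcal Lv+\mathcal R(v)$, where $\mathcal R(0)=0$ and
$$\|\mathcal R(v)-\mathcal R(v')\|_{0,\alpha}\le C\big(\|v\|_{2,\alpha}+\|v'\|_{2,\alpha}\big)\|v-v'\|_{2,\alpha}.$$
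The contraction principle gives a minimal graph $S_n'$ with $\|v\|_{2,\alpha}=O(n^{-2})$. Hence
$$\lambda(S'_n)\le1+O(n^{-2}).$$
The coefficients of the Jacobi operator change by $O(n^{-2})$, and $\varphi$ is uniformly bounded in $C^2$. So $\varphi$ remains a positive strict supersolution, and $S_n'$ is strictly stable.

**Step 4: embeddedness.** Each component of the preimage of $S_n$ in $\mathbb H^3$ is complete and has principal curvatures in $[-1,1]$. Its normal exponential map is therefore a diffeomorphism onto $\mathbb H^3$ ([Uh]; [FVP, Proposition 3.3]). So the normal graph over each component is embedded.

We claim that distinct components are at distance at least $c/n$, for some $c>0$. A sufficiently short segment joining two of them either avoids all the horoballs $\{z\ge2\}$ or lies in one horoball $\{z>1\}$.

In the first case, the segment joins distinct lifted boundary planes of blocks outside the cusps. Its length is bounded below by a constant, because the truncated blocks are compact and of only two types.

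In the second case, it joins two different lifted annuli. These lie below height $Cn$, in slabs separated by Euclidean distance at least $d_0$. So its length is at least $c/n$.

This proves the claim. Since $\|v\|_\infty=O(n^{-2})$, the surface $S'_n$ is embedded for large $n$.

**Step 5: Dehn filling.** Fix $n$ so large that the above holds and $\lambda(S_n')<1+\varepsilon/2$. Fill each cusp of $N_n$ along the slope given by the meridian plus $q$ times the level longitude. The filled manifold $M_q$ is the mapping torus of a product of powers of Dehn twists of $S$. By Step 2, $S'_n$ is isotopic to its fibre.

By Thurston's Dehn filling theorem [BP, Chapter E], $M_q$ is hyperbolic for large $q$. Moreover, the metrics can be chosen to converge smoothly, on compact subsets of $N_n$, to the metric of $N_n$.

The Jacobi operator of $S'_n$ is invertible. So the implicit function theorem gives minimal surfaces in $M_q$ that converge smoothly to $S_n'$. For large $q$ they are embedded, strictly stable and isotopic to the fibre, and they satisfy $\lambda<1+\varepsilon$. ∎
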